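\documentclass[11pt,twoside]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{maintheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand\Z{\mathbb{Z}}
\newcommand\F{\mathbb{F}}
\newcommand\fa{\mathfrak{a}}
\newcommand\fb{\mathfrak{b}}
\newcommand\fe{\mathfrak{e}}
\newcommand\ff{\mathfrak{f}}
\newcommand\m{\mathfrak{m}}
\newcommand\ten{\otimes}
\newcommand\Spec{\mathrm{Spec}\,}
\newcommand\Ann{\mathrm{Ann}}
\newcommand\End{\mathrm{End}}

\begin{document}
\title{Lagrange's Theorem for Deformations of Finite Group Schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

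Grothendieck asked (\cite{SGA3} VIII, Remarque 7.3.1) whether a finite flat group scheme of order $n$ must satisfy the identity $g^n=1$. Over a field it does (\cite{SGA3} VII$_{\mathrm{A}}$, 8.5), and the general case reduces to that of an Artinian local base. We have:
$$
\text{Group scheme over a field} \leadsto \text{Artinian deformations} \leadsto \text{Arbitrary families},
$$
and the question is how much of Lagrange's theorem survives the first arrow. Finite group schemes in characteristic zero are \'etale, so the whole problem lies in non-zero characteristic. It also involves deforming a product and a coproduct simultaneously. These are the two features for which Pridham introduced simplicial deformation complexes, and \cite{Pri} \S 3.2.1 constructs the complex governing these deformations.

Obstruction theory, however, treats one small extension at a time, and each extension might multiply the exponent of the group by the residue characteristic $p$. The positive results therefore restrict either the group or the base. Deligne settled the commutative case, and Oort and Tate the case of prime order (\cite{OT}). Schoof (\cite{Sch}) dealt with Artinian bases whose maximal ideal satisfies $\m^p=p\m=0$, and Torti (\cite{Tor}) with a family of non-commutative special fibres. Some restriction is necessary: a counterexample of order $4$, over a ring of characteristic $4$, was announced in 2026 (\cite{Mat}). This leaves the case of equal characteristic.

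In this paper, I prove that in characteristic $p$ Lagrange's theorem holds up to a factor which is at worst the square of a logarithm, with no restriction on the group and no further restriction on the base.

\begin{maintheorem}
Let $G$ be a finite flat group scheme of order $n$ over an $\F_p$-scheme, and let $p^k$ be the largest power of $p$ dividing $n$. Then $G$ is killed by $nq$, for a power $q$ of $p$ with
$$
q \le \max(p,k^2).
$$
If $k \le p$, then $G$ is killed by $np$.
\end{maintheorem}

Thus, for fixed $p$, the largest exponent of a group scheme of order $n$ lies between $n$ and $O(n \log^2 n)$. I have not been able to decide whether the factor $q$ can be removed, so Grothendieck's question in equal characteristic is not completely answered here.

The theorem follows from an exact identity, which is valid in mixed characteristic as well. Let $G$ be connected of order $p^k$ over an Artinian local ring, and let $\fa_r$ be the ideal of the locus $g^r=1$ in $G$. Writing $\fa^{[q]}$ for the ideal generated by the $q$th powers of elements of $\fa$, Theorem \ref{product} states that
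$$
\fa_{p^k}\cdot \prod_{i=0}^{k-2} \fa_{p^i}^{[p^{k-1-i}]}=0.
$$
For $k=1$, this is the statement that group schemes of order $p$ are killed by $p$.

As in Deligne's proof, the main tool is a determinant on the regular representation. Deligne applies it to a character, and a non-commutative group has too few of these. Instead, I use only the fact that translation is a free action. A weak form of the Lefschetz formula says that the trace of $g$ on the regular representation is supported on the locus $g=1$. In Section \ref{twisted} this is extended to every Witt coordinate of the characteristic polynomial, and the Cayley--Hamilton theorem then gives the identity above. Regarding characteristic polynomials as Witt vectors is due to Almkvist (\cite{Alm}). The additivity used in Section \ref{twisted} is a weak form of Amitsur's formula (\cite{Ami}), and the group of power series which appears there is the one underlying the Witt vectors with coefficients of \cite{DKNP}.

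Finally, I show in Section \ref{nilpotent} that no extra factor is needed, over any base, for group schemes of small nilpotency class. Section \ref{example} gives a self-contained version of the mixed characteristic counterexample, for comparison.

\tableofcontents

\section{Pre-requisites}

This section fixes notation and collects the standard facts which will be needed. Rings are commutative, except for rings of endomorphisms, and $p$ is a prime.

\subsection{Finite flat group schemes}

By a finite flat group scheme of order $n$ we mean one which is finite locally free of constant rank $n$. It need not be commutative. We write $[r]:G \to G$ for the morphism of schemes $g \mapsto g^r$, and say that $G$ is killed by $r$ if $[r]$ factors through the identity section.

\begin{theorem}[Deligne]\label{deligne}
A commutative finite flat group scheme is killed by its order.
\begin{proof}
\cite{OT} \S 1.
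\end{proof}
\end{theorem}

\begin{lemma}\label{reduce}
Let $G$ be a finite flat group scheme of order $n$ over a ring $R$, and suppose that $G$ is not killed by $ne$. Then $G$ has a model $G_0$ over a finitely generated subring $R_0 \subset R$, and $R_0$ has an Artinian local quotient $R'$ with finite residue field, such that the identity component $H$ of $G_0\ten_{R_0}R'$ is not killed by $|H|e$.
\begin{proof}
A model $G_0=\Spec A_0$ exists because $G$ is finitely presented. By Krull's intersection theorem, $A_0$ embeds in the product of the $A_0/\m^iA_0$, for $\m$ ranging over the maximal ideals of $R_0$. Hence $G_0\ten R'$ is not killed by $ne$ for some $R'=R_0/\m^i$, and $R_0/\m$ is finite by the Nullstellensatz.

The quotient of $G_0\ten R'$ by $H$ is \'etale, of order $n/|H|$ (\cite{Tat} 3.7). It is locally constant, so is killed by its order. If $H$ were killed by $|H|e$, then $G_0\ten R'$ would be killed by $ne$.
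\end{proof}
\end{lemma}

Observe that if $p^c=0$ in $R$, then the same is true in $R'$, and that any group identity satisfied by $G$ is satisfied by $H$.

\begin{lemma}\label{connected}
Let $R$ be an Artinian local ring with perfect residue field $\kappa$ of characteristic $p$, and let $G=\Spec A$ be a connected finite flat group scheme over $R$. Then $A$ is an Artinian local ring, and $G$ has order $p^k$ for some $k$. The augmentation ideal $I \subset A$ is generated by $d$ elements, where $d \le k$ is the dimension of the Lie algebra of the special fibre.
\begin{proof}
By \cite{Wat} 14.4, we have $A\ten_R\kappa \cong \kappa[x_1,\ldots,x_d]/(x_1^{p^{e_1}},\ldots,x_d^{p^{e_d}})$, with all $e_i \ge 1$. Now apply Nakayama's lemma.
\end{proof}
\end{lemma}

\subsection{Witt vectors}

Let $B$ be a ring. Every $f \in 1+TB[[T]]$ can be written uniquely as
$$
f=\prod_{i \ge 1}(1-w_i(f)T^i),
$$
and we call the $w_i(f) \in B$ its Witt coordinates. The coordinate $w_i(f)$ depends only on $f$ mod $T^{i+1}$. Two rules are immediate:
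\begin{enumerate}
\item[(W1)] For $y \in B$, we have $w_i(f(yT))=y^iw_i(f)$.
\item[(W2)] We have $w_{ri}(f(T^r))=w_i(f)$, and $w_j(f(T^r))=0$ if $r \nmid j$.
\end{enumerate}

The coordinates of a product or an inverse are given by universal integer polynomials without constant term. The formula
$$
-T\frac{f'}{f}=\sum_{N \ge 1}\Big(\sum_{i \mid N} i\,w_i(f)^{N/i}\Big)T^N
$$
shows that the $N$th such polynomial only involves coordinates whose indices divide $N$. This justifies the following definition.

\begin{definition}\label{witt}
For $s \ge 0$, let $W_{s+1}(B)$ be the set $B^{s+1}$, with the abelian group structure for which
\begin{eqnarray*}
1+TB[[T]] &\to& W_{s+1}(B)\\
f &\mapsto& (w_1(f),w_p(f),\ldots,w_{p^s}(f))
\end{eqnarray*}
is a homomorphism. This is the additive group of $p$-typical Witt vectors of length $s+1$. It is functorial in $B$, with zero element $(0,\ldots,0)$.
\end{definition}

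For an endomorphism $a$ of a finite free $B$-module, we abbreviate $w_i(\det(1-Ta))$ to $w_i(a)$. The next lemma is a case of the $p$-typical decomposition of the big Witt vectors.

\begin{lemma}\label{typical}
Let $B$ be a $\Z_{(p)}$-algebra, and $a$ an endomorphism of a finite free $B$-module. If $w_{p^j}(a^l)=0$ for all $j \le s$ and all $l\ge 1$ prime to $p$, then $\det(1-Ta)$ is a polynomial in $T^{p^{s+1}}$.
\begin{proof}
If not, there is a least $N$ with $p^{s+1}\nmid N$ and $w_N(a) \ne 0$. Write $N=lp^j$, with $l$ prime to $p$ and $j \le s$. Then $\det(1-Ta)=f_1f_2$, where $f_1$ is a finite product of factors $1-wT^i$ with $p^{s+1}\mid i$, and
$$
f_2 \equiv 1-w_N(a)T^N \mod T^{N+1}.
$$
Let $\zeta$ be a primitive complex $l$th root of unity, and work over $B\ten_{\Z}\Z[\zeta]$, which contains $B$. For a power series $f$, put $f^{\natural}(T)=\prod_{u=0}^{l-1}f(\zeta^uT)$. Then
$$
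\det(1-Ta)^{\natural}=\det(1-T^la^l), \qquad (1-wT^i)^{\natural}=(1-w^{l/e}T^{il/e})^e,
$$
where $e=\gcd(i,l)$. Thus $f_1^{\natural}$ is a polynomial in $T^{lp^{s+1}}$, and $lp^{s+1}>N$. Since $l \mid N$, we obtain
$$
\det(1-T^la^l)\equiv f_2^{\natural}\equiv 1-l\,w_N(a)T^N \mod T^{N+1}.
$$
Hence $w_{p^j}(a^l)=l\,w_N(a)\ne 0$, a contradiction.
\end{proof}
\end{lemma}

\section{Determinants of Twisted Operators}\label{twisted}

Throughout this section, $B$ is a ring, $V$ is a commutative $B$-algebra which is finite and free as a $B$-module, and $\gamma$ is a $B$-algebra automorphism of $V$. We regard each $h \in V$ as an element of $\End_B(V)$, acting by multiplication, so that
$$
\gamma \circ h=\gamma(h)\circ\gamma.
$$

\subsection{Definitions}

\begin{definition}
For $r \ge 1$, let $J_r \subset V$ be the ideal generated by the elements $\gamma^r(f)-f$, for $f \in V$. This is the ideal of the fixed locus of $\gamma^r$. Define
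$$
\ff_r(\gamma)=\{y \in B \colon y\cdot 1 \in J_r\}.
$$
\end{definition}

\begin{definition}
For $r \ge 1$, let $\Gamma_r\subset \End_B(V)[[T]]$ be the set of power series
$$
1+\sum_{i \ge r}h_i\gamma^iT^i, \qquad h_i \in V.
$$
\end{definition}

Since $(h\gamma^i)(h'\gamma^j)=h\gamma^i(h')\,\gamma^{i+j}$, each $\Gamma_r$ is a group under multiplication. Successive approximation shows that, for any $x \in \Gamma_r$ and any $N$, there are $h_i \in V$ with
\begin{equation}\label{factor}
x \equiv (1-h_r\gamma^rT^r)(1-h_{r+1}\gamma^{r+1}T^{r+1})\cdots(1-h_N\gamma^NT^N) \mod T^{N+1}.
\end{equation}

\subsection{The support of a Witt coordinate}

\begin{proposition}\label{support}
For all $s \ge 0$,
$$
w_{p^j}(\gamma)\cdot\prod_{i=0}^{s}\ff_{p^i}(\gamma)^{[p^{s-i}]}=0 \qquad (0 \le j \le s).
$$
\begin{proof}
Let
$$
\phi:\Gamma_1 \to W_{s+1}(B)
$$
be the determinant, followed by the map of Definition \ref{witt}. This is a group homomorphism, and $\phi(x)$ depends only on $x$ mod $T^{p^s+1}$. By (W2), the element $\phi(1-h\gamma^rT^r)$ is zero unless $r=p^i$ for some $i \le s$, in which case
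\begin{equation}\label{coords}
\phi(1-h\gamma^{r}T^{r})=\big(\underbrace{0,\ldots,0}_{i},\,w_1(h\gamma^{r}),\,w_p(h\gamma^{r}),\,\ldots,\,w_{p^{s-i}}(h\gamma^{r})\big).
\end{equation}

For $0 \le i \le s+1$, let $\fe_i \subset B$ be the ideal generated by the elements
$$
w_{p^j}(h\gamma^{p^u}), \qquad h \in V,\quad u \ge i,\quad u+j \le s.
$$
Thus $\fe_0\supset \fe_1 \supset \ldots \supset \fe_{s+1}=0$, and $w_{p^j}(\gamma)\in \fe_0$ for $j \le s$. It will therefore suffice to prove that
\begin{equation}\label{step}
\ff_{p^i}(\gamma)^{[p^{s-i}]}\,\fe_i \subset \fe_{i+1} \qquad (0 \le i \le s).
\end{equation}

Fix $i$, set $r=p^i$, and let $\bar{\phi}:\Gamma_1 \to W_{s+1}(B/\fe_{i+1})$ be the reduction of $\phi$. By (\ref{factor}) and (\ref{coords}), $\bar{\phi}$ vanishes on $\Gamma_{r+1}$. Define
$$
\psi:V \to W_{s+1}(B/\fe_{i+1}),\qquad \psi(h)=\bar{\phi}(1-h\gamma^rT^r).
$$
This map is additive, because
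$$
(1-h\gamma^rT^r)(1-h'\gamma^rT^r)\big(1-(h+h')\gamma^rT^r\big)^{-1}\in \Gamma_{2r}\subset\Gamma_{r+1}.
$$

Next, apply the identity $\det(1-ab)=\det(1-ba)$ to $a=f$ and $b=h\gamma^rT^r$, for $f,h \in V$. We have $ab=hf\gamma^rT^r$ and $ba=h\gamma^r(f)\gamma^rT^r$, so
$$
\psi(hf)=\psi(h\gamma^r(f)).
$$
By additivity, $\psi$ vanishes on the whole of the ideal $J_r$.

Now take $y \in \ff_r(\gamma)$ and $h \in V$. Then $yh \in J_r$, so $\psi(yh)=0$. Since $y$ is a scalar, (W1) and (\ref{coords}) turn this into the statement that
$$
y^{p^j}w_{p^j}(h\gamma^r)\in \fe_{i+1}\qquad (0 \le j \le s-i).
$$
The ideal $\fe_i$ is generated by $\fe_{i+1}$ and these elements $w_{p^j}(h\gamma^r)$. Hence $y^{p^{s-i}}\fe_i \subset \fe_{i+1}$, which proves (\ref{step}).
\end{proof}
\end{proposition}

\begin{remark}
For $s=0$, the proposition says that the trace of $\gamma$ is killed by every function on the base which vanishes on the fixed locus. In general, $\fe_i$ may be thought of as recording orbits of length at least $p^i$. The powers appear because, in the coordinate of weight $p^s$, an orbit of length $p^i$ can be counted with multiplicity $p^{s-i}$.
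\end{remark}

\section{Deformation of Finite Group Schemes}

\subsection{The product formula}\label{prodsn}

Fix $R$, $G=\Spec A$, $I$, $k$ and $d$ as in Lemma \ref{connected}, with $k \ge 1$. We do not yet assume that $p=0$ in $R$. Write $n=p^k$ and $m=p^{k-1}$.

\begin{definition}
For $r \ge 1$, let $\fa_r \subset A$ be the ideal generated by $[r]^*(I)$.
\end{definition}

Thus $\fa_r$ cuts out the locus $g^r=1$, and $G$ is killed by $r$ if and only if $\fa_r=0$.

We apply Section \ref{twisted} to translation by the universal point of $G$. Let $B=A$, and let $V=A\ten_RA$ be the ring of functions $f(g,x)$ on $G\times_R G$, regarded as a $B$-algebra through the variable $g$. It is free of rank $n$. Define
$$
(\gamma f)(g,x)=f(g,gx),
$$
so that $(\gamma^rf)(g,x)=f(g,g^rx)$.

\begin{lemma}\label{ideals}
For all $r \ge 1$:
\begin{enumerate}
\item $\fa_r$ is generated by $d$ elements.
\item $\fa_{lr}=\fa_r$ for $l$ prime to $p$.
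\item $\fa_r \subset \ff_r(\gamma)$.
\item $\fa_r$ is the ideal generated by the matrix entries of $\gamma^r-1$.
\item $\fa_{pr}\subset p\fa_r+\fa_r^p$.
\end{enumerate}
\begin{proof}
$ $
\begin{enumerate}
\item Apply $[r]^*$ to the generators of $I$.
\item The map $[l]^*$ acts on $I/I^2$ as multiplication by the unit $l$, so $\fa_l=I$ by Nakayama's lemma. Now apply $[r]^*$.
\item The ideal $J_r$ cuts out the locus $g^rx=x$ in $G \times_R G$. This is the same closed subscheme as the locus $g^r=1$, so $J_r=\fa_rV$.
\item Over any quotient of $B$, translation by $g^r$ is the identity if and only if $g^r=1$.
\item Writing $\gamma^r=1+N$, we have $\gamma^{pr}-1 \in pN\Z[N]+N^p$. Now use part 4.\qedhere
\end{enumerate}
\end{proof}
\end{lemma}

Write
$$
\det(1-T\gamma)=1+c_1T+\ldots+c_nT^n, \qquad P_s=\prod_{i=0}^s\fa_{p^i}^{[p^{s-i}]}.
$$

\begin{lemma}\label{coeffs}
If $s \ge 0$ and $p^{s+1}\nmid i$, then $P_sc_i=0$.
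\begin{proof}
Take $l$ prime to $p$. For all $u \ge 0$, Lemma \ref{ideals} gives
$$
\fa_{p^u}=\fa_{lp^u}\subset\ff_{lp^u}(\gamma)=\ff_{p^u}(\gamma^l).
$$
Applying Proposition \ref{support} to $\gamma^l$, we see that $w_{p^j}(\gamma^l)\in \Ann(P_s)$ for all $j \le s$. By Lemma \ref{typical}, the image of $\det(1-T\gamma)$ over $B/\Ann(P_s)$ is a polynomial in $T^{p^{s+1}}$.
\end{proof}
\end{lemma}

\begin{theorem}\label{product}
We have
$$
\fa_{p^k}\cdot\prod_{i=0}^{k-2}\fa_{p^i}^{[p^{k-1-i}]}=0.
$$
\begin{proof}
Let $Q=\prod_{i=0}^{k-2}\fa_{p^i}^{[p^{k-1-i}]}$, the empty product being $A$. Then $P_{k-1}=Q\fa_m$, and $Q \subset P_{k-2}$ if $k \ge 2$.

The Cayley--Hamilton theorem gives $\gamma^n+c_1\gamma^{n-1}+\ldots+c_n=0$. Evaluating on $1 \in V$, we find that $1+c_1+\ldots+c_n=0$. Subtracting,
$$
\gamma^n-1=-\sum_{i=1}^{n-1}c_i(\gamma^{n-i}-1).
$$
We show that $Q$ kills each term on the right.

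If $m \nmid i$, then $k \ge 2$, and Lemma \ref{coeffs} gives $Qc_i \subset P_{k-2}c_i=0$.

If $m \mid i$, then $\gamma^{n-i}-1$ is a multiple of $\gamma^m-1$, so its entries lie in $\fa_m$. Since $n \nmid i$, Lemma \ref{coeffs} gives $Q\fa_mc_i=P_{k-1}c_i=0$.

Therefore $Q(\gamma^n-1)=0$, and $Q\fa_n=0$ by part 4 of Lemma \ref{ideals}.
\end{proof}
\end{theorem}

\subsection{Characteristic $p$}

If $p=0$ in $R$, then $\fa_r^{[p^j]}$ cuts out the locus where $g^r$ lies in the $j$th Frobenius kernel. We now compare these ideals with the powers of $\fa_m$.

\begin{corollary}\label{local}
In the situation of Section \ref{prodsn}, suppose that $p=0$ in $R$. Then
$$
\fa_n\,\fa_m^{d(k-1)}=0,
$$
and $G$ is killed by $np^t$ whenever $p(p^t-1)\ge d(k-1)$.
\begin{proof}
By Lemma \ref{ideals}, we now have $\fa_{pr}\subset\fa_r^p$ for all $r$. Take $0 \le i \le k-2$, and put $e=p^{k-1-i}$, so that $\fa_m \subset \fa_{p^i}^e$. A monomial of degree $de$ in the $d$ generators of $\fa_{p^i}$ is divisible by the $e$th power of one of them. Hence
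$$
\fa_m^d\subset\fa_{p^i}^{de}\subset\fa_{p^i}^{[e]}.
$$
Multiplying these $k-1$ inclusions together, Theorem \ref{product} gives the first statement. For the second,
$$
\fa_{np^t}\subset\fa_n^{p^t}=\fa_n\,\fa_n^{p^t-1}\subset\fa_n\,\fa_m^{p(p^t-1)}=0.\qedhere
$$
\end{proof}
\end{corollary}

\begin{theorem}\label{main}
Let $G$ be a finite flat group scheme of order $n$ over an $\F_p$-scheme, and let $p^k$ be the largest power of $p$ dividing $n$. Let $q\ge 1$ be the least power of $p$ with
$$
p(q-1)\ge k(k-1).
$$
Then $G$ is killed by $nq$. We have $q \le p$ if $k \le p$, and $q<k^2$ if $k>p$.
\begin{proof}
The statement is local on the base. By Lemma \ref{reduce}, it suffices to show that $H$ is killed by $|H|q$, for $H$ connected of order dividing $n$ over an Artinian local $\F_p$-algebra with finite residue field. Such an $H$ has order $p^{k'}$ with $k' \le k$, and the Lie algebra of its special fibre has dimension $d \le k'$. We may assume that $k' \ge 1$. Then $d(k'-1)\le k(k-1)$, and Corollary \ref{local} applies.

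If $k \le p$, then $p(p-1)\ge k(k-1)$, so $q \le p$. If $k>p$, then $q \ge p$, and minimality gives $q-p<k(k-1)$. Hence $q<k^2-k+p<k^2$.
\end{proof}
\end{theorem}

\begin{remark}
The bound does not involve the length of the Artinian base. It therefore applies to all the equal characteristic deformations of a given finite group scheme at once, and in particular to the versal one.
\end{remark}

\subsection{Mixed characteristic}

Over a base of characteristic $p^c$, the same argument gives a bound which depends on the base only through $c$.

\begin{corollary}\label{mixed}
Let $G$ be a finite flat group scheme of order $n$ over a $\Z/p^c$-scheme, with $c \ge 1$, and define $q$ as in Theorem \ref{main}. Then $G$ is killed by $nqp^{c-1}$.
\begin{proof}
By Lemma \ref{reduce}, it suffices to show that $H$ is killed by $|H|qp^{c-1}$, for $H=\Spec A$ as in Section \ref{prodsn}, of order dividing $n$. Theorem \ref{main}, applied modulo $p$, gives $\fa_{|H|q}\subset pA$. If $\fa_r \subset p^iA$ with $i \ge 1$, then part 5 of Lemma \ref{ideals} gives $\fa_{pr}\subset p^{i+1}A$. The result follows by induction.
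\end{proof}
\end{corollary}

\subsection{Nilpotent group schemes}\label{nilpotent}

Say that $G$ has class at most $c$ if all the groups $G(S)$ are nilpotent of class at most $c$. This does not provide a filtration by flat subgroup schemes, so Theorem \ref{deligne} cannot be applied step by step. However, we may change the group law.

\begin{theorem}[Lazard]\label{lazard}
Every nilpotent group $\Gamma$ of class less than $p$, and of exponent a power of $p$, carries an abelian group law $+$ on its underlying set, such that $r\cdot g=g^r$ for all $r \in \Z$. Every homomorphism between such groups respects $+$.
\begin{proof}
This is the additive part of the Lazard correspondence: see \cite{Laz} Ch.~II, or \cite{Khu} Ch.~10.
\end{proof}
\end{theorem}

\begin{theorem}\label{class}
Let $G$ be a finite flat group scheme of order $n$ and class at most $c$, over any base. If $c<p$ for every prime $p$ with $p^2 \mid n$, then $G$ is killed by $n$.
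\begin{proof}
By Lemma \ref{reduce}, we may assume that $G$ is as in Section \ref{prodsn}, of order $p^k$. If $k=1$, then Theorem \ref{product} says that $\fa_p=0$.

Otherwise $c<p$, and $G$ is killed by a power of $p$, by Corollary \ref{mixed}. Theorem \ref{lazard} gives an abelian group law on $G(S)$, functorial in $S$. By Yoneda's lemma, the underlying scheme of $G$ thus becomes a commutative finite flat group scheme, with the same order and the same maps $[r]$. Now apply Theorem \ref{deligne}.
\end{proof}
\end{theorem}

\begin{corollary}
Let $G=\Spec A$ be a finite flat group scheme of order $p^k$ over a ring $R$. If $G$ is commutative modulo an ideal $\fb\subset R$ with $\fb^{p-1}=0$, then $G$ is killed by $p^k$.
\begin{proof}
Let $I$ be the augmentation ideal. The commutator map $G\times_R G \to G$ is trivial modulo $\fb$, and when either argument is $1$. It therefore pulls $I$ back into
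$$
(I\ten I)\cap\fb(A\ten A)=\fb(I \ten I),
$$
the equality holding because $I\ten I$ is a direct summand of $A \ten A$. For an $R$-algebra $S$ and $g \in G(S)$, let $\fa(g)\subset S$ be the ideal generated by $g^*(I)$. Then $\fa([g,h])\subset\fb\,\fa(g)\,\fa(h)$. An iterated commutator of $p$ elements thus has its ideal contained in $\fb^{p-1}S=0$, so $G$ has class at most $p-1$.
\end{proof}
\end{corollary}

\section{An Example in Mixed Characteristic}\label{example}

This section shows that the ideal $\fa_{p^k}$ of Theorem \ref{product} can be non-zero, so that Theorem \ref{class} needs some hypothesis on $G$. The idea of using a degenerate group of affine transformations is taken from the example of order $4$ in \cite{Mat}. Nothing above depends on this section.

\subsection{The base}

Let $M$ be the quotient of $\F_p[b_1^{\pm1},b_2^{\pm1}]$ by the span of those monomials in which some exponent is non-negative. This is a module over $\Z[b_1,b_2]$. In $M$, set
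$$
\mu=b_1^{-p}b_2^{-p},\qquad e_1=b_1^{-2p}b_2^{-p},\qquad e_2=b_1^{-p}b_2^{-2p}.
$$
Make $\Z[b_1,b_2]\oplus M$ into a ring with $M^2=0$, and let $R$ be its quotient by $p-\mu$. Since $pM=0$, the multiples of $p-\mu$ are the elements $(pf,-f\mu)$, for $f \in \Z[b_1,b_2]$. Hence $M$ embeds in $R$, with $R/M=\F_p[b_1,b_2]$. In $R$ we have
$$
e_ib_j^p=p\delta_{ij},\qquad pe_i=0,\qquad p^2=0,\qquad pb_2^{p-1}\ne0.
$$

\subsection{The group}

For $x=(x_1,x_2)$, put $\lambda(x)=1+b_1x_1+b_2x_2$. The product
$$
x*y=x+\lambda(x)y
$$
is associative, with identity $0$, and $\lambda(x*y)=\lambda(x)\lambda(y)$. Define polynomials over $\Z[b_1,b_2]$ by
$$
D=\frac{\lambda^p-1-b_1^px_1^p-b_2^px_2^p}{p},\qquad
C_j=\frac{(x_j+\lambda(x)y_j)^p-x_j^p-\lambda(x)^py_j^p}{p},
$$
and write $\delta f=f(x*y)-f(x)-\lambda(x)^pf(y)$. Then $\delta(\lambda^p-1)=0$ and $\delta(x_j^p)=pC_j$, so $\delta D=-b_1^pC_1-b_2^pC_2$. Over $R$, the polynomials
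$$
f_i=x_i^p+e_iD
$$
therefore satisfy $\delta f_i=0$.

Let $G=\Spec R[x_1,x_2]/(f_1,f_2)$. The elements $x_1^ix_2^jf_1^uf_2^v$, with $0\le i,j<p$ and $u,v \ge 0$, form an $R$-basis of $R[x_1,x_2]$, since they do so modulo the nilpotent ideal $M$. Thus $G$ is finite and free of rank $p^2$, with basis the $x_1^ix_2^j$. On $G$ the $x_i$ are nilpotent, so $\lambda$ is invertible. The equations $\delta f_i=0$ show that $G$ is closed under $*$, and under the inverse $x \mapsto -\lambda(x)^{-1}x$, so $G$ is a group scheme.

\begin{proposition}
The group scheme $G$ is not killed by its order.
\begin{proof}
On $G$ we have $b_j^px_j^p=-pD$, so $\lambda^p=1-pD$. The $r$th power of $x$ is $(1+\lambda+\ldots+\lambda^{r-1})x$. Since $p^2=0$,
$$
\sum_{i<p^2}\lambda^i=\Big(\sum_{i<p}\lambda^{pi}\Big)\Big(\sum_{i<p}\lambda^i\Big)=\Big(1-\binom{p}{2}D\Big)\,p\,(\lambda-1)^{p-1}.
$$
The first factor on the right is a unit, $D$ being nilpotent. The first coordinate of the $p^2$th power of $x$ is therefore a unit multiple of $p(b_1x_1+b_2x_2)^{p-1}x_1$. As $px_1^p=0$, the coefficient of the basis element $x_1x_2^{p-1}$ in this expression is $pb_2^{p-1}\ne0$.
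\end{proof}
\end{proposition}

\addcontentsline{toc}{section}{Bibliography}
\begin{thebibliography}{DKNP22}

\bibitem[Alm74]{Alm}
G.~Almkvist.
The Grothendieck ring of the category of endomorphisms.
\emph{J. Algebra}, 28:375--388, 1974.

\bibitem[Ami80]{Ami}
S.~A. Amitsur.
On the characteristic polynomial of a sum of matrices.
\emph{Linear and Multilinear Algebra}, 8:177--182, 1980.

\bibitem[DKNP22]{DKNP}
E.~Dotto, A.~Krause, T.~Nikolaus and I.~Patchkoria.
Witt vectors with coefficients and characteristic polynomials over non-commutative rings.
\emph{Compositio Math.}, 158:366--408, 2022.

\bibitem[Khu98]{Khu}
E.~I. Khukhro.
\emph{$p$-Automorphisms of Finite $p$-Groups}.
Cambridge University Press, 1998.

\bibitem[Laz54]{Laz}
M.~Lazard.
Sur les groupes nilpotents et les anneaux de Lie.
\emph{Ann. Sci. \'Ecole Norm. Sup. (3)}, 71:101--190, 1954.

\bibitem[Mat26]{Mat}
A.~Mathew.
A finite free group scheme of order four not killed by four.
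Announcement, with a formal verification in Mathlib, 2026. (Cited from memory.)

\bibitem[OT70]{OT}
F.~Oort and J.~Tate.
Group schemes of prime order.
\emph{Ann. Sci. \'Ecole Norm. Sup. (4)}, 3:1--21, 1970.

\bibitem[Pri03]{Pri}
J.~P. Pridham.
Deformations via simplicial deformation complexes.
arXiv preprint, 2003.

\bibitem[Sch01]{Sch}
R.~Schoof.
Finite flat group schemes over local Artin rings.
\emph{Compositio Math.}, 128:1--15, 2001.

\bibitem[SGA3]{SGA3}
M.~Demazure and A.~Grothendieck.
\emph{Sch\'emas en groupes}.
Lecture Notes in Mathematics 151--153. Springer, 1970.

\bibitem[Tat97]{Tat}
J.~Tate.
Finite flat group schemes.
In \emph{Modular Forms and Fermat's Last Theorem}, pages 121--154. Springer, 1997.

\bibitem[Tor25]{Tor}
E.~Torti.
Lagrange's theorem for a class of finite flat group schemes over local Artin rings.
\emph{Doc. Math.}, 2025. arXiv:2411.12129.

\bibitem[Wat79]{Wat}
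W.~C. Waterhouse.
\emph{Introduction to Affine Group Schemes}.
Springer, 1979.

\end{thebibliography}
\end{document}
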